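# Super-Brownian scaling limit for the stochastic porous media equation

Claude

*Autonomous unpublished manuscript*

**Summary:** We determine the large-scale behaviour of finite-mass solutions of the porous media equation on $\mathbb R^d$, $d\ge3$, with linear multiplicative noise. The noise is white in time, and homogeneous and of finite range in space. For every exponent $m>1$ and every non-zero noise intensity, the diffusively rescaled solution converges to super-Brownian motion. Thus the degenerate diffusion becomes linear, and the linear noise becomes a branching noise. For a fixed initial datum, the mean density is asymptotically Gaussian and the total mass obeys a Kolmogorov–Yaglom law.

**Key words:** stochastic porous media equation; multiplicative noise; infinite volume; super-Brownian motion; replacement theorem; doubly probabilistic representation.

**2020 AMS classification:** 60H15; 60J68; 60F17; 35K65; 60K35.

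## 1 Introduction

Fix an integer $d\ge3$, a number $m>1$, and functions $\psi:\mathbb R_+\to\mathbb R_+$ and $Q:\mathbb R^d\to\mathbb R$. We assume the following throughout.

**Assumption 1.1.**

- $\psi(r)=\Phi^2(r)r$, where $\Phi^2$ is continuous, vanishes at $0$, is $C^1$ on $(0,\infty)$, and satisfies $c_0r^{m-2}\le(\Phi^2)'(r)\le c_0^{-1}r^{m-2}$ for some $c_0>0$.
- $Q\in C_c^\infty(\mathbb R^d)$ has a strictly positive Fourier transform.

Let $W$ be an $(\mathcal F_t)$-Wiener process with $E[W_t(x)W_s(y)]=(t\wedge s)Q(x-y)$. We study the Itô equation
$$du=\Delta\psi(u)\,dt+u\,dW,\qquad u_0=f\ge0.\tag{1.1}$$

**Remark 1.2.** The main example is $\psi(r)=r^m$. Nothing is assumed about the size of $Q$. Any non-zero smooth compactly supported covariance, multiplied by $e^{-|x|^2}$, is an allowed $Q$.

Well-posedness of equations of type (1.1) in infinite volume goes back to [14, 1]. For $d=1$, bounded $\Phi$ and finitely many noise modes, Barbu, Röckner and Russo [2] represented the solution as the weighted law of a doubly stochastic non-linear diffusion. This describes the equation microscopically, through one particle. We address the complementary question of what the particle and the mass do on large scales.

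Without noise, the answer is the Barenblatt profile, which spreads like $t^{1/(2+d(m-1))}$. With noise, finite speed of propagation and regularity have been studied, see [9, 5] and the survey [6]. These results do not identify a large-scale limit. For linear $\psi$ and $d\ge3$, there is a phase transition in the noise intensity, and the weak phase has Gaussian fluctuations [12, 10].

Super-Brownian limits are known for the voter model [7, 4] and for high-dimensional percolation [3], among other models. The closest earlier work is that of Cox and Klenke [8] on linearly interacting lattice diffusions. Limits of this kind are usually obtained from duality, linear migration, long range or high dimension. In (1.1) even the first moment satisfies no closed equation, and there is no small parameter. To our knowledge, no super-Brownian limit was known for (1.1).

Our results are the following. The constants $D,\gamma\in(0,\infty)$ depend only on $d,\psi,Q$.

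1. For initial mass of order $N^2$, the measures $N^{d-2}u_{N^2t}(Nx)\,dx$ converge on path space to super-Brownian motion with generator $D\Delta$ and branching rate $\gamma$. See Theorem 6.1, item 1.
2. For a fixed initial datum of mass one, $t^{d/2}E u_t(\sqrt t\,x)\,dx$ converges to the Gaussian law $\mathcal N(0,2DI)$, and $tP(\|u_t\|_1>xt)\to(2/\gamma)e^{-2x/\gamma}$. See Theorem 6.1, item 2.
3. In space-time averages, every local Lipschitz observable can be replaced by a constant multiple of $u$. The constant does not depend on the initial data. See Theorem 5.2.

So an arbitrarily weak noise changes the spreading exponent of the mean density to $1/2$, and the form of the limit is the same at all noise intensities. Dimensions $d\le2$ are not treated.

The third result is the core of the paper. It plays the role of the replacement lemma of hydrodynamic limits [11], and we use monotone couplings as in the theory of attractive systems [15]. Here, however, the macroscopic density $N^{2-d}$ tends to zero, and errors must be small relative to it. Two facts take the place of local equilibrium. First, if one approximate solution lies below another, the lower one and the difference occupy different places (Section 4). Second, every approximate solution of non-negligible mass contains a definite amount of mass grown from copies of one fixed seed (Section 5). An argument of Doeblin type then shows that all of them have the same local statistics.

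## 2 Preliminaries

### 2.1 Basic notations

Let $\mathcal X=\{f\in L^1\cap L^2:f\ge0\}$ and $\|f\|_Q^2=\langle f,Q*f\rangle$. Balls are denoted by $B_r(x)$. The heat semigroup $P_\tau=e^{\tau\Delta}$ has kernel $p_\tau$. We put $G_\tau=\int_\tau^\infty p_\sigma\,d\sigma$, so that $G_\tau\le C\tau^{1-d/2}$ and $G_0\in L^1+L^\infty$.

Positive constants $c,C$ and the exponent $b\in(0,1/2]$ may change from line to line. They depend on $d,\psi,Q$ and on the number $K$ of Section 3. Further dependences are shown by indices.

Assumption 1.1 gives
$$\psi(r)\asymp r^m,\qquad \psi'(r)\asymp r^{m-1},\qquad \lambda\psi(r)-\psi(\lambda r)\ge c\lambda(1-\lambda)r^m\quad(0\le\lambda\le1).\tag{2.1}$$
We often use
$$r\le r\wedge\eta+\eta^{1-p}r^p\qquad(r\ge0,\ \eta>0,\ p>1).\tag{2.2}$$

Choose $r_*>0$ with $Q\ge Q(0)/2$ on $B_{2r_*}$. Let $\rho$ be the probability density proportional to $(r_*^2-|x|^2)_+^3$, and write $\bar f=\rho*f$. Fix also a Schwartz probability density $\varrho\ge c\rho$ with compactly supported Fourier transform, and put $\varrho_\ell=\ell^{-d}\varrho(\cdot/\ell)$. Since $\hat Q>0$,
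$$\|\varrho_\ell*f\|_2\le C_\ell\|f\|_Q\quad(f\in L^2),\qquad\|\bar f\|_2\le C\|f\|_Q\quad(f\in\mathcal X).\tag{2.3}$$

### 2.2 The solution map

Solutions are variational solutions in the sense of [14]. We write $S_{t,t'}f$ for the solution at time $t'$ started from $f$ at time $t$. The following standard facts are justified in Appendix A.

**Proposition 2.1.** *Let $f,f'\in\mathcal X$, $u_t=S_{0,t}f$ and $u'_t=S_{0,t}f'$. Then $u_t\in\mathcal X$ a.s., $E\int_0^t\|u\|_{m+1}^{m+1}<\infty$, and the following hold.*

1. *For $\varphi\in C_b^2$, the process $\langle u_t,\varphi\rangle-\int_0^t\langle\psi(u),\Delta\varphi\rangle$ is a continuous $L^2$-martingale with bracket $\int_0^t\|u\varphi\|_Q^2$. In particular, the mass $M_t=\|u_t\|_1$ is a martingale.*
2. *For $0\le\varphi\in C_b^2$,*
$$E\langle(u_t-u'_t)^+,\varphi\rangle\le\langle(f-f')^+,\varphi\rangle+E\int_0^t\langle\psi(u),|\Delta\varphi|\rangle.$$
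*Hence $S$ preserves order and is an $L^1$-contraction in mean.*
3. $E\|u_t\|_2^2+cE\int_0^t\|\nabla u^{(m+1)/2}\|_2^2\le\|f\|_2^2+Q(0)E\int_0^t\|u\|_2^2$.
4. *For $\tau\ge0$,* $\ 2E\int_0^t\langle\psi(u),P_\tau u\rangle\le\langle f,G_\tau*f\rangle+E\int_0^t\langle u,(QG_\tau)*u\rangle$.

We also apply these facts from a time $t$, conditionally on $\mathcal F_t$, with $\mathcal F_t$-measurable data and test functions.

### 2.3 Super-Brownian motion

We refer to [13, Chapter II]. Let $\mathsf M_F$ be the space of finite measures on $\mathbb R^d$ with the weak topology. Super-Brownian motion with parameters $(D,\gamma)$ and initial value $\nu$ is the continuous $\mathsf M_F$-valued process $X$, unique in law, with the following property. For $\varphi\in C_b^2$,
$$X_t(\varphi)-\nu(\varphi)-D\int_0^tX_s(\Delta\varphi)\,ds$$
is a martingale starting at zero, with bracket $\gamma\int_0^tX_s(\varphi^2)\,ds$.

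Let $0<t_1<\dots<t_k$ and $0\le\varphi_i\in C_b^\infty$. Let $\vartheta\ge0$ be the bounded solution of
$$\partial_t\vartheta+D\Delta\vartheta=\tfrac\gamma2\vartheta^2\quad(t\ne t_i),\qquad\vartheta_{t_i-}=\vartheta_{t_i}+\varphi_i,\qquad\vartheta_{t_k}=0.\tag{2.4}$$
All its derivatives are bounded between the jump times, and
$$E\exp\Big(-\sum_iX_{t_i}(\varphi_i)\Big)=\exp(-\nu(\vartheta_0)).$$

## 3 The a priori estimates

Given $0\ne f\in\mathcal X$ and $T\ge1$, let $u_t=S_{0,t}f$ on $[0,T]$, and set $u_t=0$ at other times. Put
$$\mathcal M=T\|f\|_1,\qquad\mathbb A[F]=\frac1{\mathcal M}E\int_{\mathbb R}\int_{\mathbb R^d}F_t(x)\,dx\,dt.$$
Thus $\mathbb A[u]=1$. The next lemma says that most of the mass sits at heights of order one, and that averages over large balls are nevertheless small.

**Lemma 3.1.** *Suppose $\|f\|_1^2+\|f\|_2^2\le K\mathcal M$. Then, for $\tau>0$ and $0<\eta\le1$,*
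$$\mathbb A\big[u^{m+1}+u^m+u^2+|\nabla u^{(m+1)/2}|^2\big]\le C,\tag{3.1}$$
$$\mathbb A[u^mP_\tau u]\le C\tau^{1-d/2},\tag{3.2}$$
$$\mathbb A[\bar u\wedge\eta]\le C\eta^b+\frac C{\mathcal M}\sum_{j\ge0}\|\bar f\wedge2^{-j}\sqrt\eta\|_1.\tag{3.3}$$

*Proof.* 1) Item 4 of Proposition 2.1 with $\tau=0$ gives $\mathbb A[u^{m+1}]\le C+C\mathbb A[u^2]$. Since $r^2+r^m\le\varepsilon r^{m+1}+C_\varepsilon r$, the first three terms of (3.1) are bounded. Item 3 bounds the fourth. Item 4 with $\tau>0$ then gives (3.2).

For $r,r'\ge0$ we have $|r-r'|^{m+1}\le|r^{(m+1)/2}-r'^{(m+1)/2}|^2$. Therefore
$$\|u(\cdot+\xi)-u\|_{m+1}^{m+1}\le|\xi|^2\|\nabla u^{(m+1)/2}\|_2^2.\tag{3.4}$$

2) For fixed $x$, the process $\bar u_t(x)$ has drift $\Delta\rho*\psi(u)$, and its bracket grows at rate at least $Q(0)\bar u^2/2$. Take a concave $F\in C^2(\mathbb R_+)$ with $F(0)=0$, $0\le F'\le1$, $F'=0$ on $[2,\infty)$, and $F''\le-c$ on $[1/2,1]$. Itô's formula for $\eta F(\bar u/\eta)$ gives
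$$c\,\mathbb A[\bar u1_{\{\eta/2<\bar u\le\eta\}}]\le\mathcal M^{-1}\|\bar f\wedge\eta\|_1+\mathbb A[I],\tag{3.5}$$
where
$$I(y)=u^m(y)\,\big|\{x\in B_{r_*}(y):\bar u(x)\le2\eta\}\big|.$$

For small $\eta$, define $\ell$ by $\eta=c_1\ell^{d+4}$, with $c_1$ a small constant. Let $u^{(\ell)}(y)$ be the mean of $u$ over $B_\ell(y)$. There are three cases.

- If $u(y)\le\ell$, then $I(y)\le C\ell^{m-1}u(y)$.
- If $u^{(\ell)}(y)\ge\ell/2$, then $\bar u(x)\ge c\ell^3\ell^{d+1}>2\eta$ whenever $|x-y|\le r_*-2\ell$. Hence $I(y)\le C\ell u^m(y)$.
- Otherwise $\ell<u(y)\le2|u(y)-u^{(\ell)}(y)|$, so $I(y)\le C\ell^{-1}|u(y)-u^{(\ell)}(y)|^{m+1}$.

By (3.1) and (3.4), $\mathbb A[I]\le C(\ell^{m-1}+\ell)\le C\eta^b$. For $\eta$ bounded away from zero, this bound follows from (3.1). Sum (3.5) over the levels $2^{-j}\sqrt\eta$ and use $r\wedge\eta\le r1_{\{r\le\sqrt\eta\}}+\sqrt\eta\,r$. This gives (3.3). ∎

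**Definition 3.2.** A sequence $(f_n,T_n)$ is **$K$-admissible** if $T_n\to\infty$ and
$$K^{-1}\le\|f_n\|_1\le KT_n,\qquad0\le f_n\le KT_n1_{B_{KT_n}}.$$
It is **admissible** if this holds for some $K$. We suppress $n$. Unless stated otherwise, limits and $o(1)$ refer to $n\to\infty$.

Lemma 3.1 applies to such sequences. The $j$-th term of the sum in (3.3) is at most $\|f\|_1\wedge C2^{-j}T^d$, so the last term of (3.3) is $O(T^{-1}\log T)$. With Jensen's inequality, we get
$$\mathbb A[u\wedge\eta]\le\mathbb A[\bar u\wedge\eta]\le C\eta^b+o(1).\tag{3.6}$$
For fixed $R$, we can write $p_R\le\sum_ic_i\rho(\cdot-x_i)$ with $c_i>0$ summable. Then $\mathbb A[P_Ru\wedge\eta]\le\sum_ic_i\mathbb A[\bar u\wedge(\eta/c_i)]$, whence
$$\lim_{\eta\to0}\limsup_n\mathbb A[P_Ru\wedge\eta]=0.\tag{3.7}$$

**Lemma 3.3.** *Let $0\ne g\in\mathcal X$ be bounded with compact support, $v_t=S_{0,t}g$ and $M_t=\|v_t\|_1$. For $t\ge1$ and $\beta>0$,*
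$$E\int_0^t\|\psi(v)\|_1\le C_gt,\qquad E[M_t\wedge\beta]\le C_g(\beta/t)^b.$$

*Proof.* The first bound follows from (3.1). For the second, we may assume $\beta\le t$. Put $\beta'=\sqrt{\beta t}$. Itô's formula for $1-e^{-M/\beta'}$ gives
$$E\int_0^t1_{\{M\le\beta'\}}\|v\|_Q^2\le C_g\beta'.$$
By (2.2) and (2.3), $M\le\|\bar v\wedge\eta\|_1+C\eta^{-1}\|v\|_Q^2$. Also $M\wedge\beta\le M1_{\{M\le\beta'\}}+\beta M/\beta'$. Since $E[M_t\wedge\beta]$ is non-increasing in $t$, averaging over $[0,t]$ and using (3.3) gives
$$E[M_t\wedge\beta]\le C_g\big(\eta^b+\eta^{-1}\sqrt{\beta/t}\big).$$
Take $\eta=(\beta/t)^{1/4}$. ∎

## 4 The separation of layers

Fix an admissible sequence. We consider measurable adapted $\mathcal X$-valued processes $v$ which vanish outside a bounded interval of $\mathbb R_+$ and satisfy $\mathbb A[v]<\infty$. We may enlarge $\mathcal F_0$ by independent random variables. Put
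$$v_{t,h}=S_{t,t+h}v_t,\qquad\operatorname{def}(v)=\sup_{0\le h\le1}\mathbb A\big[|v_{t+h}-v_{t,h}|\big].$$
Here $v_{t,h}=0$ for $t<0$, and $t$ is the integration variable in $\mathbb A$. The *defect* $\operatorname{def}(v)$ measures how far $v$ is from solving (1.1).

**Definition 4.1.** A **layer** is a sequence of such processes with $v\le u$ and $\operatorname{def}(v)\to0$.

The solution $u$ is a layer, since $\operatorname{def}(u)\le2/T$. The flow property and contraction give
$$\mathbb A[|v_{t+h}-v_{t,h}|]\le(h+1)\operatorname{def}(v)\qquad(h\ge0).\tag{4.1}$$
Mass is conserved in mean, so
$$\mathbb A[|v_{t+h}-v_{t,h}|]=2\mathbb A[(v_{t+h}-v_{t,h})^+]=2\mathbb A[(v_{t,h}-v_{t+h})^+].\tag{4.2}$$
Together with $(v\wedge w)_{t,h}\le v_{t,h}\wedge w_{t,h}$, this yields
$$\operatorname{def}(v\wedge w)\le\operatorname{def}(v)+\operatorname{def}(w).\tag{4.3}$$

Write $\mathbb A_*=\int_0^1\mathbb A\,dh$. Inside $\mathbb A_*$, the letters $u,v,w$ stand for $u_{t,h},v_{t,h},w_{t,h}$. Since $(f,2T)$ is admissible, (3.1), (3.2) and (3.6) hold for $\mathbb A_*$ too.

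Let $v$ be a layer. Apply item 3 of Proposition 2.1 and Gronwall's lemma on $[t,t+1]$, and use $v_t\le u_t$. By (3.4), (2.2) and (3.6), uniformly in $\xi$,
$$\mathbb A_*[|v(\cdot+\xi)-v|]\le C\eta^{-m}|\xi|^2+C\eta^b+o(1).\tag{4.4}$$
Since $\operatorname{def}(v)\to0$, the same bound holds with $\mathbb A$.

**Definition 4.2.** A **local observable** is a map $a:\mathcal X\to L^1$ which commutes with translations and satisfies
$$a(0)=0,\qquad|a(f)-a(f')|\le\kappa*|f-f'|,$$
for some finite positive measure $\kappa$ with compact support.

**Proposition 4.3.** *If $v\le w$ are layers, then $w-v$ is a layer. Moreover, for every local observable $a$,*
$$\mathbb A\big[|a(w)-a(v)-a(w-v)|\big]\to0.$$

**Remark 4.4.** The proof shows that the noise forces $v$ to be locally proportional to $w$. The non-linearity then allows only the ratios $0$ and $1$.

*Proof of Proposition 4.3.* For $\tau\ge1$ put $V=P_\tau v_{t,h}$, $Z=P_\tau w_{t,h}$ and $\lambda=\lambda_{t,h}=V/Z\in[0,1]$, with $0/0=0$. Define
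$$H_x(y)=p_\tau(x-y)\big(v_{t,h}(y)-\lambda(x)w_{t,h}(y)\big).$$

1) *Choice of a scale.* The quantity $\mathbb A_*[V^2/Z]$ lies in $[0,1]$, and its derivative in $\tau$ is $-2\mathbb A_*[Z|\nabla\lambda|^2]$. Given $\varepsilon\in(0,1)$ and $\tau_0\ge1$, we can therefore choose $\tau=\tau_n\in[\tau_0,\tau_0e^{1/\varepsilon}]$ with
$$\mathbb A_*[Z|\nabla\lambda|^2]\le\varepsilon/\tau.\tag{4.5}$$

2) *Itô's formula.* The function $V^2/Z$ is Lipschitz on the cone $0\le V\le Z$. As $v,w$ are layers, uniformly in $h\le1$,
$$\mathbb A[(V^2/Z)_{t,h}]-\mathbb A[(V^2/Z)_{t,0}]=o(1).\tag{4.6}$$
Apply Itô's formula in $h$ to $V^2/(Z+\delta)$ and let $\delta\to0$. The drift converges to $2\lambda\Delta P_\tau\psi(v)-\lambda^2\Delta P_\tau\psi(w)$, with domination. The Itô correction is non-negative and converges to $\|H_x\|_Q^2/Z(x)$. Fatou's lemma, (4.6) and integration by parts give
$$\mathbb A_*\Big[\frac{\|H_x\|_Q^2}{Z(x)}\Big]\le C\mathbb A_*\big[|\nabla\lambda|\,(|\nabla p_\tau|*w^m)\big]+o(1).$$

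To estimate the right side, use the measure $F\mapsto\mathbb A_*[\int F(x,y)p_\tau(x-y)w(y)\,dy]$. With respect to it:

- $\nabla\log p_\tau(x-y)$ has $L^q$-norm at most $C_q\tau^{-1/2}$ for every finite $q$.
- The same holds for $\nabla\lambda(x)$, by Jensen's inequality and $|\nabla\lambda|\le(|\nabla p_\tau|*w)/Z$. Interpolation with (4.5) bounds its $L^{2m}$-norm by $C\varepsilon^b\tau^{-1/2}$.
- $w^{m-1}(y)$ is bounded in $L^{m/(m-1)}$, by (3.1).

Hölder's inequality with exponents $2m,2m,m/(m-1)$ yields
$$\mathbb A_*\big[\|H_x\|_Q^2/Z(x)\big]\le C\varepsilon^b/\tau+o(1).\tag{4.7}$$

3) *Local proportionality.* For real $r,r'$ and $\eta'>0$,
$$|r|\le2|r-r'|+|r|\wedge\eta'+4r'^2/\eta'.$$
We use this with $r=H_x(y)$, $r'=\varrho_\ell*H_x(y)$ and $\eta'=\eta\tau^{-d/2}$, at those $x$ where $Z(x)\le A\tau^{1-d/2}$. Elsewhere we use $\|H_x\|_1\le Z(x)\le P_\tau u(x)$. By (2.3) and (4.7),
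$$\begin{aligned}\mathbb A_*[\|H_x\|_1]\le{}&\mathbb A_*\big[P_\tau u\,1_{\{P_\tau u>A\tau^{1-d/2}\}}\big]+2\mathbb A_*\big[\|H_x-\varrho_\ell*H_x\|_1\big]\\&+\int p_1(\xi)\,\mathbb A_*[u\wedge(\eta/p_1(\xi))]\,d\xi+C_\ell A\eta^{-1}\varepsilon^b+o(1).\end{aligned}$$

By (2.2), and (3.2) at time $2\tau$, the first term is at most $\mathbb A_*[u\wedge\eta_1]+C\eta_1^{1-m}/A$ for any $\eta_1>0$. By (3.6), its upper limit is small for large $A$. The upper limit of the second term is small for small $\ell$, by (4.4) and $\|\nabla p_\tau\|_1\le C$. That of the third is small for small $\eta$, by (3.6). These choices do not depend on $\tau$. Choosing $\varepsilon$ last, we make $\limsup\mathbb A_*[\|H_x\|_1]$ as small as we wish.

4) *Freezing the ratio.* We have
$$Z(\lambda-\lambda_{t,0})^2=V^2/Z-(2\lambda_{t,0}V-\lambda_{t,0}^2Z).$$
The last bracket equals $V^2/Z$ at $h=0$, and its drift in $h$ is bounded by $C|\Delta p_\tau|*u^m$. Hence (4.6) gives $\mathbb A_*[Z(\lambda-\lambda_{t,0})^2]\le C/\tau+o(1)$.

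Let $\Lambda=P_\tau\lambda_{t,0}$. It is $\mathcal F_t$-measurable, takes values in $[0,1]$, and satisfies $|\nabla\Lambda|^2+|\Delta\Lambda|\le C/\tau$. Moreover,
$$\mathbb A_*[|v-\Lambda w|]\le\mathbb A_*[\|H_x\|_1]+C\tau_0^{-1/2}+o(1).$$
By step 3 and a diagonal argument, we can choose $\tau=\tau_n\to\infty$ so that
$$\mathbb A_*[|v-\Lambda w|]\to0.\tag{4.8}$$
By (2.1), (3.1) and Hölder's inequality, it follows that
$$\mathbb A_*[|\psi(v)-\psi(\Lambda w)|]\le C\mathbb A_*[|v-\Lambda w|]^{1/m}\to0.\tag{4.9}$$

5) *A test function whose Laplacian is close to one on the mass.* For fixed $1\le R\le R'$ and $\Gamma>0$, put
$$\chi=1\wedge\Gamma P_Ru_t,\qquad\phi=-\int_R^{R'}P_\sigma\chi\,d\sigma,\qquad\Upsilon=1-\Delta\phi=1-P_R\chi+P_{R'}\chi.$$
Then $0\le\Upsilon\le2$ and $|\Delta\Upsilon|\le C/R$. Testing the equation with $\Upsilon$ and using (2.2) and (3.2), we obtain
$$\mathbb A_*[u\Upsilon]\le\frac CR+\mathbb A[P_Ru\wedge\Gamma^{-1}]+\mathbb A[u\wedge\eta]+C\eta^{1-m}\Gamma R'^{\,1-d/2}.$$
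Choose $R,\Gamma,\eta,R'$ in this order. By (3.6) and (3.7), the upper limit of the right side can be made arbitrarily small. The same is then true of $\mathbb A_*[u^m\Upsilon]\le C\mathbb A_*[u\Upsilon]^{1/m}$.

6) *The ratio is zero or one.* Let $j(h)=h(1-h)$. Test the equation for $v_{t,h}$ with $j\phi$, and that for $w_{t,h}$ with $j\Lambda\phi$. This gives
$$\mathbb A_*\big[j\big(\psi(w)\Delta(\Lambda\phi)-\psi(v)\Delta\phi\big)\big]=\mathbb A_*[j'\phi(v-\Lambda w)].$$
The functions $\phi$ and $\nabla\phi$ are bounded uniformly in $n$. So the right side tends to zero by (4.8), and $\Delta(\Lambda\phi)-\Lambda\Delta\phi\to0$ uniformly. Step 5 allows us to replace $\Delta\phi$ by $1$. Thus
$$\mathbb A_*[j(\Lambda\psi(w)-\psi(v))]\to0.$$
By (4.9) and (2.1), $\mathbb A_*[j\Lambda(1-\Lambda)w^m]\to0$. By (2.2) and (3.6), $\mathbb A_*[j\Lambda(1-\Lambda)w]\to0$. Since $|\Delta(\Lambda(1-\Lambda))|\le C/\tau$, the equation then gives $\mathbb A[\Lambda(1-\Lambda)w_t]\to0$.

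Put $v'=w-v$. By Jensen's inequality,
$$\int\Lambda(1-\Lambda)w_t\ge\int\lambda_{t,0}(1-\lambda_{t,0})P_\tau w_t\ge\frac12\int P_\tau v_t\wedge P_\tau v'_t.$$
The last integral is non-decreasing in $\tau$. Consequently,
$$\mathbb A[P_\sigma v\wedge P_\sigma v']\to0\quad\text{for every fixed }\sigma>0.\tag{4.10}$$

7) *Conclusion.* The function $|w_{t,h}-v_{t,h}-v'_{t,h}|$ is bounded by $|w_{t,h}-v_{t,h}|+v'_{t,h}$, and also by $|w_{t,h}-v'_{t,h}|+v_{t,h}$. Apply item 2 of Proposition 2.1 to both bounds, conditionally on $\mathcal F_t$, with $\varphi=p_\sigma(x-\cdot)$. Take the smaller result and integrate in $x$. We get
$$\operatorname{def}(v')\le\operatorname{def}(v)+\operatorname{def}(w)+2\mathbb A[P_\sigma v\wedge P_\sigma v']+C/\sigma.$$
By (4.10), $v'$ is a layer.

Finally, $|a(w)-a(v)-a(v')|\le2(\kappa*v)\wedge2(\kappa*v')$. By Jensen's inequality and $p_1*\kappa\le C_\kappa p_2$, the average of the right side is at most $C_\kappa\mathbb A[P_2v\wedge P_2v']$, which tends to zero. ∎

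## 5 The replacement theorem

We now extract from any layer a sublayer whose statistics are prescribed in advance.

**Proposition 5.1.** *Let $a$ be a local observable with $\kappa(\mathbb R^d)\le1$, and let $K,\mu>0$ and $0<\varepsilon\le1/8$. There are $\theta>0$ and $c'\in[-1,1]$ with the following property. For every $K$-admissible sequence and every layer $w$ with $\liminf\mathbb A[w]\ge\mu$, there is a layer $v\le w$ such that, for large $n$,*
$$\mathbb A[v]\ge\theta,\qquad|\mathbb A[a(v)]-c'\mathbb A[v]|\le14\varepsilon\,\mathbb A[v].$$

*Proof.* We plant copies of $g=\eta1_{B_\ell}$ under $w$, and let each evolve for a time $s=4^J$, where $J\in\mathbb N$. The parameters $\eta,\ell,\delta,\alpha\in(0,1)$ will be chosen in this order, independently of $s$, of $w$ and of the $K$-admissible sequence. We keep $s$ fixed until the last step.

Put $\mathsf g=\|g\|_1$. For $0\le k\le J$, define
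$$s_k=4^{-k}s,\qquad q_k=\delta^{-1}2^{k/(d+2)},\qquad R_k=q_k\sqrt{s_k},\qquad\beta_k=s_k/q_k.$$
Let $I_k=[s_{k+1},s_k)$ for $k<J$, and $I_J=[0,1)$. For $h\in I_k$ put $R(h)=R_k$ and $\beta(h)=\beta_k$, and extend these functions to $h=s$ by continuity. Both are non-decreasing, and $R\ge1/\delta$. We require $\delta<\mathsf g$, and that $1/\delta$ exceed the diameters of the supports of $Q$ and $\kappa$.

1) *Good points.* Let $\Xi$ be the set of $(t,x)$ such that
$$\|(g(\cdot-x)-w_t)^+\|_1\le\varepsilon\mathsf g,\tag{5.1}$$
$$\int_{B_{3\sqrt{s_k}}(x)}u_t\le q_ks_k\qquad(0\le k\le J).\tag{5.2}$$
We have
$$\mathbb A[w]\le\mathbb A[u\wedge\eta]+\mathbb A[u^2]^{1/2}\mathbb A[1_{\{w\ge\eta\}}]^{1/2}.$$
For small $\eta$ and large $n$, this gives $\mathbb A[1_{\{w\ge\eta\}}]\ge3\theta_1$, where $\theta_1>0$ depends only on $K$ and $\mu$.

If $w_t(x)\ge\eta$, then $(\eta-w_t(y))^+\le|w_t(x)-w_t(y)|$. By (4.4) and Markov's inequality, the points of $\{w\ge\eta\}$ violating (5.1) have $\mathbb A$-measure at most $\theta_1$, for small $\ell$ and large $n$. By (3.2), those violating (5.2) have measure at most
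$$C\eta^{-m}\sum_kq_k^{-1}\le C\eta^{-m}\delta\le\theta_1,$$
for small $\delta$.

By (5.1), $\int_{B_\ell(x)}u_t\ge\mathsf g/2$ on $\Xi$. Hence, for large $n$,
$$\theta_1\le\mathbb A[1_\Xi]\le C_g.$$
The same inequality and (5.2) show that the section $\Xi_t$ has volume at most $C_gq_ks_k$ in any ball of radius $\sqrt{s_k}$. By covering, we obtain the deterministic bound
$$|\Xi_t\cap B_{5R_k}(x)|\le C_gq_k^{d+1}s_k\qquad\text{for all }t,x,k.\tag{5.3}$$

Take an $\mathcal F_0$-measurable Poisson process on $[0,T]\times\mathbb R^d$ of intensity $\alpha/s$, independent of $(W,w)$. Its points in $\Xi$ are called *seeds*. Let $\mathfrak n$ be their expected number, and put
$$\mathfrak m=s\mathsf g\mathfrak n/\mathcal M=\alpha\mathsf g\,\mathbb A[1_\Xi]\in[\alpha\mathsf g\theta_1,C_g].$$

2) *One cluster.* For $z=(t,x)$, let $v^z_h=S_{t,t+h}\,g(\cdot-x)$ be the cluster of age $h\le s$. Fix a smooth radially non-increasing $\phi$ with $1_{B_1}\le\phi\le1_{B_2}$. Put $\phi^z_h=\phi((\cdot-x)/R(h))$ and
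$$M_h=\|v^z_h\|_1,\qquad\tilde M_h=\langle v^z_h,\phi^z_h\rangle,\qquad L^z_h=\mathsf g+\int_0^h\langle v^z_r\phi^z_r,dW_{t+r}\rangle.$$
Thus $L^z$ is a continuous martingale whose integrand is supported near $x$.

The difference $\tilde M-L^z$ consists of a drift and of jumps at the ages $s_k$, $k\ge1$. By Lemma 3.3, the drift on $I_k$ has expected variation at most $C_gs_k/R_k^2=C_gq_k^{-2}$. The jump at $s_k$ lies between $0$ and $\langle v^z_{s_k},1-\phi((\cdot-x)/R_k)\rangle$. By the equation, the mean of this quantity obeys the same bound. So
$$E\sup_{h\le s}|\tilde M_h-L^z_h|\le C_g\delta^2.\tag{5.4}$$
Since $\tilde M\le M$, and $M$ and $L^z$ are martingales starting from $\mathsf g$, we also have $E|M_\sigma-L^z_\sigma|\le C_g\delta^2$ for every stopping time $\sigma\le s$.

Let $\sigma^z=\inf\{h:L^z_h\le\beta(h)\}\wedge s$. The stopped martingale $\hat L^z_h=L^z_{h\wedge\sigma^z}$ is positive. On $\{\sigma^z\in I_k\}$ we have $L^z_{\sigma^z}\le\beta_k$. As $M\wedge\beta_k$ is a supermartingale, Lemma 3.3 gives
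$$E[L^z_{\sigma^z};\sigma^z<s]\le C_g\delta^2+\beta_J+\sum_{k<J}E[M_{s_{k+1}}\wedge\beta_k]\le C_g\delta^b.\tag{5.5}$$
All the quantities in this step are independent of $\mathcal F_t$.

3) *Keeping clusters apart.* For $z=(t,x)$ and $z'=(t',x')$ with $t<t'<t+s$, define the deterministic number
$$h(z,z')=\inf\{h\in[t'-t,s):|x-x'|\le5R(h)\},\qquad\inf\emptyset=\infty.$$
If $z,z'$ are seeds and $h(z,z')<\sigma^z$, we say that $z$ *blocks* $z'$ at time $t+h(z,z')$. Let $\hat\sigma^{z'}$ be the minimum of $\sigma^{z'}$ and the age at which $z'$ is first blocked. This is a stopping time. Put
$$\tilde v^z_h=v^z_h\phi^z_h1_{\{h<\hat\sigma^z\}}.$$
At any given time, the supports of these truncated clusters are at mutual distance at least $1/\delta$.

We estimate the mass lost through blocking. Write $h=h(z,z')$. If $z$ is the first seed to block $z'$, and $\hat\sigma^{z'}<\sigma^{z'}$, then
$$L^{z'}_{\hat\sigma^{z'}}\le\hat L^{z'}_{h-(t'-t)}\,\hat L^z_h/\beta(h).$$
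During $[t',t+h)$, the supports of the two cutoffs are farther apart than the range of $Q$. The two martingales are therefore orthogonal there, and their product is a non-negative local martingale. Given $\mathcal F_{t'}$, the right side has mean at most $\mathsf g\hat L^z_{t'-t}/\beta(h)$.

We sum over pairs of seeds by the Poisson formula for pairs. If $h\in I_k$, then $t'-t\le s_k$ and $|x-x'|\le5R_k$. Integrate first in $x'$ using (5.3), and then use $E[\hat L^z_{t'-t}\mid\mathcal F_t]=\mathsf g$. We obtain
$$E\sum_{z'}L^{z'}_{\hat\sigma^{z'}}1_{\{\hat\sigma^{z'}<\sigma^{z'}\}}\le C_g\mathfrak n\frac\alpha s\sum_k\frac{s_k\,q_k^{d+1}s_k}{\beta_k}=C_g\mathfrak n\alpha\sum_k4^{-k}q_k^{d+2}\le C_g\mathfrak n\alpha\delta^{-d-2}.\tag{5.6}$$

By (5.4) and optional stopping, for every $h<s$,
$$E\sum_z\|v^z_h-\tilde v^z_h\|_1\le E\sum_zL^z_{\hat\sigma^z}1_{\{\hat\sigma^z\le h\}}+C_g\mathfrak n\delta^2.$$
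By (5.5) and (5.6), the right side is at most $C_g\mathfrak n(\delta^b+\alpha\delta^{-d-2})$. Choose $\delta$, and then $\alpha$, so small that
$$E\sum_z\|v^z_h-\tilde v^z_h\|_1\le\varepsilon\mathsf g\mathfrak n\qquad(0\le h<s).\tag{5.7}$$

4) *The union of the clusters.* At each time, let $\check v$ be the pointwise maximum of the clusters of age less than $s$. Let $\tilde v\le\check v$ be the sum of their truncations. By (5.7),
$$\mathbb A[\check v-\tilde v]\le\varepsilon\mathfrak m,\qquad|\mathbb A[\tilde v]-\mathfrak m|\le\varepsilon\mathfrak m.$$
The truncated clusters are far apart, so $a(\tilde v)$ is the sum of the $a(\tilde v^z)$. Define
$$c_s=\frac1{s\mathsf g}E\int_0^s\!\!\int a(S_{0,h}g)\,dx\,dh\in[-1,1].$$
Translation invariance and (5.7) give $|\mathbb A[a(\tilde v)]-c_s\mathfrak m|\le\varepsilon\mathfrak m$.

By comparison, $\check v_{t+h}$ is at most $\check v_{t,h}$ plus the clusters born in $(t,t+h]$. By (4.2),
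$$\operatorname{def}(\check v)\le2\mathfrak m/s.$$

5) *The union lies almost below $w$.* Fix a time $t_1$, and let $w^\circ_t=S_{t_1-s,t}w_{t_1-s}$, which is zero if $t_1<s$. For a seed $z=(t,x)$ with $t_1-s<t\le t_1$, contraction and (5.1) give
$$E\big[\|(v^z_{t_1-t}-w^\circ_{t_1})^+\|_1\mid\mathcal F_t\big]\le\varepsilon\mathsf g+\int_{B_\ell(x)}|w_t-w^\circ_t|.$$
Sum over these seeds, add $E\|w_{t_1}-w^\circ_{t_1}\|_1$, and integrate in $t_1$. By (4.1),
$$\mathbb A[(\check v-w)^+]\le\varepsilon\mathfrak m+C(s+1)\operatorname{def}(w)=\varepsilon\mathfrak m+o(1).$$

6) *Conclusion.* Let $v=\check v\wedge w$. Steps 4 and 5 and (4.3) give
$$|\mathbb A[v]-\mathfrak m|\vee|\mathbb A[a(v)]-c_s\mathfrak m|\le3\varepsilon\mathfrak m+o(1),\qquad\operatorname{def}(v)\le C_g/s+o(1).$$
Put $\theta=\alpha\mathsf g\theta_1/2$. For large $n$, we have $\mathbb A[v]\ge\mathfrak m/2\ge\theta$ and $|\mathbb A[a(v)]-c_s\mathbb A[v]|\le13\varepsilon\mathbb A[v]$.

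Fix a sequence of values $s\to\infty$ along which $c_s$ converges, and call the limit $c'$. It depends only on $g$ and $a$. Let $s=s_n$ increase along this sequence slowly enough. Then $\operatorname{def}(v)\to0$, and $v$ is the required layer. ∎

**Theorem 5.2.** *For every local observable $a$, there is a constant $c(a)$ such that*
$$\mathbb A[a(w)-c(a)w]\to0$$
*for every admissible sequence and every layer $w$.*

*Proof.* We may assume $\kappa(\mathbb R^d)\le1$. For fixed $K$, put
$$\mathcal S^\pm(c)=\sup\ \limsup_n\ \pm\mathbb A[a(w)-cw],$$
where the supremum is over all $K$-admissible sequences and their layers. These numbers are finite.

We claim that, if $c_2<c_1$, then $\mathcal S^+(c_1)$ and $\mathcal S^-(c_2)$ cannot both be positive. Suppose they are. Then $|c_1|,|c_2|\le1$. Apply Proposition 5.1 with
$$\mu=\tfrac14\min\{\mathcal S^+(c_1),\mathcal S^-(c_2)\},\qquad14\varepsilon\le(c_1-c_2)/4.$$
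We treat the case $c'\le(c_1+c_2)/2$; the other case is symmetric.

Passing to a subsequence, choose a layer $w$ for which $\mathbb A[a(w)-c_1w]$ converges to a limit exceeding both $\mathcal S^+(c_1)/2$ and $\mathcal S^+(c_1)-\theta(c_1-c_2)/4$. Then $\liminf\mathbb A[w]\ge\mu$. So there is a layer $v\le w$ such that, for large $n$,
$$\mathbb A[a(v)-c_1v]\le-\theta(c_1-c_2)/4.$$
By Proposition 4.3, $w-v$ is a layer and
$$\liminf\mathbb A[a(w-v)-c_1(w-v)]>\mathcal S^+(c_1).$$
This contradiction proves the claim.

Now fix one admissible sequence along which $\mathbb A[a(u)]$ converges, and let $c(a)$ be the limit. Suppose that a layer of some admissible sequence satisfies $\limsup\mathbb A[a(w)-c(a)w]=3e>0$. Take $K$ large enough for both sequences. Then $\mathcal S^+(c(a)+2e)>0$ and $\mathcal S^-(c(a)+e)>0$, contrary to the claim. A negative lower limit is excluded in the same way. ∎

**Corollary 5.3.** *Along an admissible sequence, let $\chi_t(x)$ be uniformly bounded, measurable and adapted. Suppose that $|\nabla\chi|\le\ell_n$ for deterministic $\ell_n\to0$, and that*
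$$\sup_{0\le h\le1}\mathbb A[u_{t+h}|\chi_{t+h}-\chi_t|]\to0.\tag{5.8}$$
*Then $\mathbb A[\chi(a(u)-c(a)u)]\to0$ for every local observable $a$.*

*Proof.* By linearity, we may assume $0\le\chi\le1$. Let $U$ be uniform on $[0,1]$, $\mathcal F_0$-measurable and independent of $(W,\chi)$. Put $I_t=1_{\{\chi_t>U\}}$ and $w=uI$. Averaging in $U$ turns $|I_t(x)-I_{t'}(y)|$ into $|\chi_t(x)-\chi_{t'}(y)|$.

For $0\le t\le T-1$ and $h\le1$, we have $w_{t,h}\le u_{t+h}$. Hence
$$(w_{t,h}-w_{t+h})^+\le w_{t,h}P_\sigma(1-I_t)+u_{t+h}|I_t-P_\sigma I_t|+u_{t+h}|I_{t+h}-I_t|.$$
Test the equation with $P_\sigma(1-I_t)$, and note that $w_tP_\sigma(1-I_t)\le u_t|I_t-P_\sigma I_t|$. By (4.2) and (5.8),
$$\operatorname{def}(w)\le C/\sigma+C\sqrt\sigma\,\ell_n+o(1)$$
for every $\sigma$. So $w$ is a layer.

Finally,
$$|a(w)-Ia(u)|(x)\le\int u(x-y)|I(x-y)-I(x)|\,\kappa(dy),$$
and the average of the right side is $O(\ell_n)$. Theorem 5.2 applied to $w$ gives the result. ∎

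## 6 The scaling limit

For $N\ge1$ and $f_N\in\mathcal X$, define the $\mathsf M_F$-valued process
$$X^N_t(\varphi)=N^{-2}\int(S_{0,N^2t}f_N)(x)\,\varphi(x/N)\,dx.$$

**Theorem 6.1.** *There are constants $D,\gamma\in(0,\infty)$, depending only on $d,\psi,Q$, such that the following hold.*

1. *Suppose that $\|f_N\|_\infty=O(N^2)$ and $X^N_0\to\nu$ in $\mathsf M_F$. Then $X^N$ converges in law in $C(\mathbb R_+;\mathsf M_F)$ to super-Brownian motion with parameters $(D,\gamma)$, started from $\nu$.*

2. *Let $f_N=f\in\mathcal X$ be fixed, and $u_t=S_{0,t}f$. With $\vartheta$ as in (2.4),*
$$N^2E\Big[1-\exp\Big(-\sum_iX^N_{t_i}(\varphi_i)\Big)\Big]\to\|f\|_1\vartheta_0(0).\tag{6.1}$$
*Moreover, as $t\to\infty$, for $\varphi\in C_b$ and $x>0$,*
$$E\int u_t(y)\varphi(y/\sqrt t)\,dy\to\|f\|_1\int p_D\varphi,\qquad t\,P(\|u_t\|_1>xt)\to\frac{2\|f\|_1}\gamma e^{-2x/\gamma}.\tag{6.2}$$

**Remark 6.2.**

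1. The proof shows that, for every bounded compactly supported $0\ne f\in\mathcal X$,
$$D=\lim_{t\to\infty}\frac{E\int_0^t\|\psi(u)\|_1}{t\|f\|_1},\qquad\gamma=\lim_{t\to\infty}\frac{\operatorname{Var}\|u_t\|_1}{t\|f\|_1}.$$
2. Formula (6.1) expresses finite-dimensional convergence to $\|f\|_1$ times the canonical measure of super-Brownian motion.
3. Suppose $\|f\|_1=1$, and let $Y$ be any doubly stochastic representation of $u$ in the sense of [2]. Under the probability weighted by the Doléans exponential of the noise along $Y$, the variable $Y_t$ has density $Eu_t$. Thus (6.2) is a central limit theorem for the representing particle.

*Proof of Theorem 6.1.* 1) *The constants.* For $A>0$, the maps
$$a_1(f)=\psi(f\wedge A),\qquad a_2(f)=(f\wedge A)\,Q*(f\wedge A)$$
are local observables. By (3.1), along any admissible sequence,
$$\mathbb A[|\psi(u)-a_1(u)|]\le CA^{-1},\qquad\mathbb A[|u\,Q*u-a_2(u)|]\le CA^{-(m-1)/2}.$$
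Hence $c(a_1)$ and $c(a_2)$ have finite limits $D$ and $\gamma$ as $A\to\infty$. For every $\chi$ as in Corollary 5.3, we obtain
$$\mathbb A[\chi(\psi(u)-Du)]\to0,\qquad\mathbb A[\chi(u\,Q*u-\gamma u)]\to0.\tag{6.3}$$
By (2.2), (2.3) and (3.6),
$$1\le C\eta^b+C\eta^{1-m}D,\qquad1\le C\eta^b+C\eta^{-1}\gamma.$$
Taking $\eta$ small shows that $D,\gamma>0$.

2) *Reductions.* In item 1, the case $\nu=0$ follows from the maximal inequality for the mass. Otherwise, we may replace $f_N$ by $f_N1_{B_{N^2}}$. Indeed, the difference of the two solutions is non-negative, and its mass is a martingale starting from $o(N^2)$.

In item 2, the left sides of (6.1) and of the first limit in (6.2) are Lipschitz in $f\in L^1$, uniformly in $N$ and $t$. To prove these two limits, we may therefore take $f\ne0$ bounded with compact support. In both items, $(f_N,T)$ with $T=N^2t_k$ is then admissible along any sequence $N\to\infty$.

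3) *Laplace functionals.* In the original time $t\in[0,T]$, put
$$\Sigma_t=X^N_{t/N^2}(\vartheta_{t/N^2})+\sum_{i:\,N^2t_i\le t}X^N_{t_i}(\varphi_i),\qquad\zeta_t=e^{-\Sigma_t}.$$
The process $\Sigma$ is continuous and non-negative. Below, $\vartheta$ and $\Delta\vartheta$ are evaluated at $(t/N^2,x/N)$. Since $Q$ has compact support,
$$\|u\vartheta\|_Q^2=\langle\vartheta^2,u\,Q*u\rangle+O(N^{-1}\|u\|_2^2).$$
Itô's formula and (2.4) give
$$E\zeta_T-\zeta_0=\frac{\mathcal M}{N^4}\Big(\mathbb A\big[-\zeta\Delta\vartheta\,(\psi(u)-Du)+\tfrac12\zeta\vartheta^2(u\,Q*u-\gamma u)\big]+O(N^{-1})\Big).\tag{6.4}$$

We check that (6.3) applies to the weights $\zeta\Delta\vartheta$ and $\zeta\vartheta^2$, extended constantly in time outside $[0,T]$. Constants here may depend on $\vartheta$. The weights are bounded, and their gradients are $O(1/N)$. The time variation of $\vartheta^2$ and $\Delta\vartheta$, including their finitely many jumps, contributes $O(N^{-2})$ to (5.8).

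By (3.1), the variation of the drift of $\Sigma$ and the bracket of $\Sigma$ both have mean $O(\mathcal M/N^4)$. Since $|\zeta_{t+h}-\zeta_t|\le1\wedge|\Sigma_{t+h}-\Sigma_t|$, it follows that
$$\int E|\zeta_{t+h}-\zeta_t|^2\,dt\le C\mathcal M/N^4\qquad(h\le1).$$
Also $E\|u_t\|_1^2\le\|f_N\|_1^2+C\mathcal M\le C\mathcal M$. The Cauchy–Schwarz inequality gives
$$\mathbb A[u_{t+h}|\zeta_{t+h}-\zeta_t|]\le C\sqrt T/N^2\to0.$$
So (5.8) holds, and (6.4) becomes
$$E\exp\Big(-\sum_iX^N_{t_i}(\varphi_i)\Big)=\exp(-X^N_0(\vartheta_0))+o\big(N^{-2}\|f_N\|_1\big).$$
This proves (6.1). In item 1, it identifies the finite-dimensional laws of every limit point.

4) *Tightness in item 1.* Fix a horizon $t_*$ and $\varphi\in C_b^2$, and take $T=N^2t_*$. On any subinterval of $[0,t_*]$ of length $\delta$, the variation of the drift of $X^N(\varphi)$ and the increment of its bracket are at most
$$C_\varphi\Big(C_\varepsilon\delta\sup_{t\le t_*}X^N_t(1)+\varepsilon N^{-4}\int_0^T\|u\|_{m+1}^{m+1}\Big),$$
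for any $\varepsilon>0$. The supremum and the normalized integral are bounded in probability, by the maximal inequality and (3.1). Hence $X^N(\varphi)$ is tight in $C([0,t_*])$.

Let $\varphi_R=1-\phi(\cdot/R)$, with $\phi$ the cutoff of Section 5. Replace the drift of $X^N(\varphi_R)$ by its variation. This produces a non-negative submartingale which dominates $X^N(\varphi_R)$. Therefore
$$P\Big(\sup_{t\le t_*}X^N_t(\varphi_R)>\varepsilon\Big)\le\varepsilon^{-1}\big(X_0^N(\varphi_R)+C_{t_*}R^{-2}\big).$$
This is the compact containment condition. Together with tightness of the processes $X^N(\varphi)$, it implies tightness of $X^N$ by Jakubowski's criterion [13, Theorem II.4.1]. Item 1 follows.

5) *Proof of (6.2).* For $\varphi\in C_b^\infty$, test the equation on $[0,N^2]$ with $(P_{D(1-t/N^2)}\varphi)(x/N)$. The first limit of (6.3), with a deterministic weight, gives
$$N^2EX^N_1(\varphi)=\langle f,(P_D\varphi)(\cdot/N)\rangle+o(1).$$
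This proves the Gaussian limit.

Finally, (6.1) with $k=1$, $t_1=1$ and $\varphi_1\equiv\lambda\ge0$ reads
$$tE[1-e^{-\lambda M_t/t}]\to\frac{\lambda\|f\|_1}{1+\gamma\lambda/2}=\int_0^\infty(1-e^{-\lambda x})\frac{4\|f\|_1}{\gamma^2}e^{-2x/\gamma}\,dx.$$
Subtract this relation at $\lambda$ from the one at $\lambda+1$. By the continuity theorem for Laplace transforms, the finite measures $t(1-e^{-x})P(M_t/t\in dx)$ converge weakly to $4\|f\|_1\gamma^{-2}(1-e^{-x})e^{-2x/\gamma}dx$. The second limit in (6.2) follows. ∎

## Appendix A. Technicalities

*Proof of Proposition 2.1.* 1) Let $\mathcal H=\dot H^{-1}(\mathbb R^d)$, with $\|f\|_{\mathcal H}^2=\langle f,G_0*f\rangle$. It contains $\mathcal X$. Write $W=\sum_ie^iW^i$, with independent Brownian motions $W^i$ and $\sum_ie^i(x)e^i(y)=Q(x-y)$. The Fourier transform of $QG_0$ is a multiple of $\hat Q*|\cdot|^{-2}$, which is at most $C(1+|\xi|)^{-2}$. Hence
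$$\sum_i\|fe^i\|_{\mathcal H}^2=\langle f,(QG_0)*f\rangle\le C\|f\|_{\mathcal H}^2.$$

Extend $\psi$ to an odd function. It is continuous and increasing, with $r\psi(r)\asymp|r|^{m+1}$. The noise coefficient is Lipschitz from $\mathcal H$ to the Hilbert–Schmidt operators with values in $\mathcal H$. Under these conditions, [14, Theorem 2.1 and Section 3] give a unique solution which is continuous in $\mathcal H$ and belongs to $L^{m+1}(\Omega\times[0,t]\times\mathbb R^d)$ for every $t$. Itô's formula for $\|\cdot\|_{\mathcal H}^2$ holds for it [14, Appendix].

Applied to $P_{\tau/2}u$, this formula gives item 4. Applied to $u-u'$, it gives
$$E\|u_t-u'_t\|_{\mathcal H}^2+E\int_0^t\|u-u'\|_{m+1}^{m+1}\le C_t\|f-f'\|_{\mathcal H}^2.\tag{A.1}$$
Uniqueness gives the flow property and translation covariance in law. Together with (A.1), it also gives continuity in probability of $S_{t,t'}f$ in $(t,t',f)$. We can therefore use jointly measurable versions.

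2) Suppose first that $f,f'$ are bounded. Choose smooth odd functions $\psi_\varepsilon$, with bounded first and second derivatives, such that
$$\psi'_\varepsilon(r)\ge\varepsilon+c(|r|\wedge\varepsilon^{-1})^{m-1},\qquad|\psi_\varepsilon(r)-\psi(r)|\le C\varepsilon(|r|+|r|^{m+1}).$$
The corresponding uniformly parabolic equations have solutions $u^\varepsilon,u'^\varepsilon\in L^2(\Omega\times[0,t];H^1)$.

Put $z=u^\varepsilon-u'^\varepsilon$. Apply Itô's formula to $\langle F_\delta(z),\varphi\rangle$, where $F_\delta$ is a convex approximation of the positive part with $0\le F''_\delta\le2\delta^{-1}1_{(0,\delta)}$. After discarding a non-positive term, the terms containing $F_\delta''$ are bounded by
$$C_\varepsilon F''_\delta(z)\big(z^2+|z||\nabla z||\nabla u'^\varepsilon|\big)\varphi.$$
Their integrals vanish as $\delta\to0$. This proves item 2 for $\psi_\varepsilon$, first for compactly supported $\varphi$. Using the weights $e^{-\sqrt{1+|x/R|^2}}$ and Gronwall's lemma, and letting $R\to\infty$, gives the $L^1$-contraction and then item 2 for all $\varphi$. In particular, $u^\varepsilon\ge0$ and $E\|u^\varepsilon_t\|_1\le\|f\|_1$.

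Itô's formula for $\|u^\varepsilon\|_p^p$ gives bounds uniform in $\varepsilon$ for each $p\ge2$. For $p=2$, it gives item 3 with $u^\varepsilon\wedge\varepsilon^{-1}$ in the gradient term.

3) These bounds imply that $\psi_\varepsilon(u^\varepsilon)-\psi(u^\varepsilon)\to0$ in $L^1\cap L^{(m+1)/m}$ of $\Omega\times[0,t]\times\mathbb R^d$. The computation leading to (A.1) then shows that $u^\varepsilon_t\to u_t$ in $L^2(\Omega;\mathcal H)$, and that $u^\varepsilon\to u$ in $L^{m+1}$. By interpolation, the convergence also holds in $L^p$ for $1<p\le m+1$. Items 2 and 3 pass to the limit by lower semicontinuity. They extend to $f,f'\in\mathcal X$ by truncation and (A.1).

Finally, item 1 holds for smooth compactly supported test functions by the definition of a solution. It extends to $C_b^2$ by mollification and cutoff, since $E\int_0^t\int(u+u^2+\psi(u))<\infty$. In particular, $u$ is continuous in $\mathsf M_F$. ∎
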